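# The Links–Gould invariants bound the Thurston norm

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kohli and Tahar bounded the degree of the Links–Gould polynomial of a knot by its genus. Garoufalidis and López Neumann extended this Seifert surface bound to Lie superalgebras of type I. We prove that the multivariable link invariants of these superalgebras, with arbitrary typical colours, bound the Thurston norm of every cohomology class of the link exterior. The bound is an equality on every fibred face. Up to a signed power of $q$, the corresponding extreme coefficient is the quantum invariant of the link for the semisimple part of the even subalgebra. In particular, the leading coefficient of a coloured Links–Gould polynomial of a fibred knot is its coloured Jones polynomial, up to such a factor.

## 1. Introduction

Let $\mathfrak g$ be $\mathfrak{sl}(m|n)$ with $m\ne n$, or $\mathfrak{osp}(2|2n)$. Let $N$ be its number of odd positive roots, so $N=mn$ or $N=2n$. The Links–Gould polynomial $LG$ comes from $\mathfrak{sl}(2|1)$, where $N=2$.

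### Previous results

Kohli and Tahar [KT] proved that $\operatorname{span}LG(K)\le 4g(K)$ for every knot $K$. This was extended to all typical colours of $\mathfrak{sl}(2|1)$ in [GHKKW].

The most general bound we know is due to Garoufalidis and López Neumann [GL]. For every $\mathfrak g$ as above and every typical colour, the span of the knot polynomial is at most $2Ng(K)$. For a link that bounds a Seifert surface $S$ and has the same colour on all components, the span is at most $N(1-\chi(S))$.

For $LG$ itself, López Neumann and van der Veen [LV2] showed that the top coefficient of a fibred link is a monomial in $q$. With Anghel [ALV], they showed that the top coefficient is multiplicative under Murasugi sums. They observe in [ALV] that for higher colours the top coefficient of a fibred knot need not be a monomial.

These results concern one variable and one cohomology class, the class dual to a Seifert surface. For the Alexander polynomial, McMullen [Mc] extended the genus bound to a bound on the whole Thurston norm. We prove the corresponding extension for the quantum invariants, and we identify the extreme coefficients at fibred classes for all colours.

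### The invariant

Put $\Bbbk=\mathbb C((h))$ and $q=e^{h/2}$. A *$q$-monomial* is an element $\pm q^c$ with $c\in\mathbb C$. The symbol $\doteq$ means equality up to a $q$-monomial that is independent of all other variables.

We use the distinguished simple roots $\alpha_i$, of which only $\alpha_s$ is odd, and the grading $\mathfrak g=\mathfrak g_{-1}\oplus\mathfrak g_0\oplus\mathfrak g_1$. Let $\rho=\rho_0-\rho_1$ be the difference of the half-sums of the even and odd positive roots. Define $\omega\in\mathfrak h^*$ by $(\omega,\alpha_i)=\delta_{is}$. Then $\omega$ pairs to $0$ with even roots and to $1$ with odd positive roots, so $(\omega,2\rho)=-N$.

Let $L\subset S^3$ be a framed oriented link with $\mu$ components and linking matrix $(\ell_{ij})$. Fix dominant weights $\lambda=(\lambda_1,\dots,\lambda_\mu)$. Colour $L_i$ by the typical module $V(\lambda_i+a_i\omega)$, with $a_i\in\mathbb C$ generic, and put $z_i=q^{a_i}$. Write the invariant $F'$ of Geer and Patureau-Mirand [GP] as
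$$
F'(L)=q^{\sum_{i,j}\ell_{ij}\left(a_ia_j(\omega,\omega)+2a_i(\omega,\lambda_j+\rho)\right)}\,P_L^\lambda(z_1,\dots,z_\mu). \tag{1}
$$
Up to $\doteq$, the function $P_L^\lambda$ is independent of the framing. For $\mu\ge2$ it is a Laurent polynomial. For a knot, $P_K^\lambda/P^\lambda_{\rm unknot}$ is the polynomial studied in [GL], with $t=z^2$. For $\mathfrak{sl}(2|1)$ and $\lambda=0$, this quotient is $LG(K)$.

Let $E_L$ be the exterior of $L$. Identify $H^1(E_L;\mathbb R)$ with $\mathbb R^\mu$ by evaluating on meridians, and let $x$ be the Thurston seminorm [Th]. Define
$$
\deg_\phi\sum_k c_kz^k=\max\{\phi\cdot k: c_k\neq0\},\qquad \deg_\phi(f/g)=\deg_\phi f-\deg_\phi g,\qquad \deg_\phi0=-\infty .
$$

### New results

**Theorem A.** *For every link $L$, all colours $\lambda$ and every $\phi\in H^1(E_L;\mathbb R)$,*
$$\deg_\phi P_L^\lambda\le N\,x(\phi).$$
*Equivalently, when $\mu\ge2$, the Newton polytope of $P_L^\lambda$ lies in $N$ times the dual Thurston ball.*

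For a nontrivial knot, $x(\pm1)=2g-1$ and $\deg_{\pm1}P^\lambda_{\rm unknot}=-N$. So the case $\mu=1$ recovers the genus bounds of [KT], [GHKKW] and [GL]. The link bound of [GL] corresponds to equal colours and $\phi=\pm(1,\dots,1)$.

Let $\mathfrak s=[\mathfrak g_0,\mathfrak g_0]$, which is $\mathfrak{sl}_m\oplus\mathfrak{sl}_n$ or $\mathfrak{sp}_{2n}$, with the bilinear form inherited from $\mathfrak g$. Let $J_L^\lambda$ be the Reshetikhin–Turaev invariant of $L$ coloured by the simple $U_q(\mathfrak s)$-modules whose highest weights are the restrictions of the $\lambda_i$. It is nonzero, since at $h=0$ it is the product of their dimensions. Call an integral class *fibred* if it is represented by a fibration $E_L\to S^1$.

**Theorem B.** *Suppose that $L$ is not the unknot and that $\phi$ is fibred. Then $\deg_\phi P_L^\lambda=Nx(\phi)$. The part of $P_L^\lambda$ of top $\phi$-degree is a single term $c\,z^k$, and*
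$$c\doteq J_L^\lambda .$$
*In particular, for a fibred knot $K$ of genus $g$, the coefficients of $z^{\pm2Ng}$ in $P_K^\lambda/P_{\rm unknot}^\lambda$ are $\doteq J_K^\lambda/J^\lambda_{\rm unknot}$.*

Thus the constant in Theorem A is optimal for all $\mathfrak g$ and all colours. For $\lambda=0$, the coefficient at every fibred face is a $q$-monomial. For $\mathfrak{sl}(2|1)$, the invariant $J^\lambda_L$ is the coloured Jones polynomial, which explains the observation in [ALV].

For a connected Seifert surface $S$ of $L$, let $\tau(S)$ be the coefficient of $z^{N(1-\chi(S))}$ in $P^0_L(z,\dots,z)/P^0_{\rm unknot}(z)$. Along the way we extend the theorem of [ALV], for connected surfaces, to every $\mathfrak g$.

**Theorem C.** *If $S$ is a Murasugi sum of connected surfaces $S_1$ and $S_2$, then $\tau(S)=\tau(S_1)\tau(S_2)$.*

Section 7 gives infinitely many links whose multivariable Alexander polynomial vanishes, but for which Theorem A is an equality for every $\phi$.

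**Sources of ideas.** Disc-and-band presentations are used as in [Ha, LV1, KT]. Lemma 2 generalises the key lemma of [KT]. Expectation values of intertwiners, and their asymptotics, come from Etingof and Varchenko [EV]. The use of Hopf plumbing follows [LV2]. Ozsváth and Szabó [OS] used cables to pass from the genus to the Thurston norm in Floer homology.

## 2. Preliminaries

### 2.1 Standard facts

The quantum supergroup $U$ [Ya] has generators $E_i,F_i,K_i^{\pm1}$, of which only $E_s$ and $F_s$ are odd. We have
$$
[E_i,F_j]=\delta_{ij}\frac{K_i-K_i^{-1}}{q-q^{-1}},\qquad \Delta E_i=E_i\otimes1+K_i\otimes E_i,\qquad \Delta F_i=F_i\otimes K_i^{-1}+1\otimes F_i .
$$
There is a triangular decomposition $U=U^-U^0U^+$, and $E_i\mapsto F_i$ gives an algebra isomorphism $U^+\cong U^-$.

Modules are finite-dimensional weight modules over $\Bbbk$. On vectors of weight $\nu$, $K_\gamma$ acts by $q^{(\gamma,\nu)}$, and $K_i=K_{\alpha_i}$. Morphisms preserve weight and parity. This category is ribbon. Its braiding is
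$$
c=(\text{super flip})\circ q^{({\rm wt},{\rm wt})}\circ\Theta,\qquad \Theta=1\otimes1+\sum_{\gamma>0}\Theta_\gamma,\qquad \Theta_\gamma\in U^-_{-\gamma}\otimes U^+_\gamma . \tag{2}
$$
The terms with $(\omega,\gamma)=0$ form the quasi-$R$-matrix of $U_q(\mathfrak s)$. We use the duality maps
$$
{\rm ev}(\varphi\otimes u)=\varphi(u),\qquad \widetilde{\rm coev}(1)=\sum_j(-1)^{|u_j|}u_j^*\otimes K_{2\rho}u_j .
$$
The twist on a module of highest weight $\Lambda$ is $q^{(\Lambda,\Lambda+2\rho)}$. Up to rescaling generators, these are the conventions of [GL] with the order of tensor factors reversed. This does not affect link invariants.

A dominant weight $\Lambda$ is *typical* if $(\Lambda+\rho,\beta)\ne0$ for every odd positive root $\beta$. Products over $\beta$ below range over these roots. We use the following facts [Ka, Ge, GP, GPT].

**(F1)** For typical $\Lambda$, the module $V(\Lambda)$ is simple, with an even highest weight vector $v$. The $\mathbb C[[h]]$-span of the vectors $F_{i_1}\cdots F_{i_k}v$ is a lattice. Its reduction modulo $h$ is the Kac module $\bigwedge\mathfrak g_{-1}\otimes V^0(\Lambda)$, where $V^0(\Lambda)$ is the simple $\mathfrak g_0$-module of highest weight $\Lambda$. As a $U^-$-module,
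$$
V(\Lambda)=U^-\Big/\sum_{i\ne s}U^-F_i^{\Lambda_i+1},\qquad \Lambda_i=\frac{2(\Lambda,\alpha_i)}{(\alpha_i,\alpha_i)} .
$$
(These relations hold by $\mathfrak{sl}_2$ theory, and they suffice because they do so modulo $h$.)

**(F2)** Up to parity, $V(\Lambda)^*\cong V(2\rho_1-w_0\Lambda)$, where $w_0$ is the longest element of the Weyl group of $\mathfrak s$. If the character of a tensor product of typical modules is a sum of typical characters, then the product is the direct sum of the corresponding modules, up to parity.

**(F3)** Cut a closed coloured ribbon graph along an edge with typical colour $V(\Lambda)$. The resulting $(1,1)$-tangle acts by a scalar. The product of this scalar with
$$
d(\Lambda)=\frac{\dim_qV^0(\Lambda)}{\prod_\beta\left(q^{(\Lambda+\rho,\beta)}-q^{-(\Lambda+\rho,\beta)}\right)}
$$
is an isotopy invariant $F'$, independent of the chosen edge. Here $\dim_q$ is the $U_q(\mathfrak s)$ quantum dimension. Changing the parity of the colour of a link component changes $F'$ by a sign.

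The usual *cabling rule* follows from (F3). Suppose that several components are parallel along the framing, and that the tensor product of their colours is a sum of typical modules $Y$. Then $F'$ is the sum of the invariants in which these components are replaced by one component coloured $Y$. To see this, write the identity as a sum of projections followed by inclusions, and slide each inclusion around the cable.

### 2.2 Absorbing the prefactor in (1)

Enlarge the space of weights by an orthogonal summand with basis $\zeta_+,\zeta_-$, where $(\zeta_\pm,\zeta_\pm)=0$ and $(\zeta_+,\zeta_-)=1$. The formulas above remain valid. Shifting the weights of the colour of $L_i$ by a vector $\chi_i$ in this plane multiplies $F'(L)$ by $q^{\sum\ell_{ij}(\chi_i,\chi_j)}$. Put
$$
\varpi=\omega+\zeta_+-\tfrac12(\omega,\omega)\zeta_- ,\qquad\text{so that }(\varpi,\varpi)=0 .
$$
A *label* is a weight $\nu=\bar\nu+c\zeta_-$ with $\bar\nu\in\mathfrak h^*$ dominant and $c\in\mathbb C$. Its *height* is $\eta(\nu)=(\varpi,\nu+\rho)$. Substituting in (1) gives
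$$
F'\big(L;V(\nu_1+a_1\varpi),\dots,V(\nu_\mu+a_\mu\varpi)\big)=\prod_{i,j}z_i^{2\ell_{ij}\eta(\nu_j)}\cdot P_L^{\bar\nu}(z_1,\dots,z_\mu). \tag{3}
$$
Thus $P_L^\lambda$ is simply $F'$ for labels of height zero. We record three consequences.

**(P1)** The twist on $V(\nu+a\varpi)$ is $\doteq q^{2a\eta(\nu)}$. So a change of framing multiplies $P_L^\lambda$ by a $q$-monomial.

**(P2)** Up to parity, $V(\nu+a\varpi)^*\cong V(\nu^*-a\varpi)$, where $\nu^*=2\rho_1-w_0\nu$ has height $-\eta(\nu)$. So reversing $L_i$, dualising its colour and inverting $z_i$ preserves $P_L^\lambda$ up to sign. This operation also preserves $J_L^\lambda$.

**(P3)** By (1), replacing each $\lambda_i$ by $\lambda_i+c_i\omega$ replaces $z_i$ by $q^{c_i}z_i$, up to $\doteq$.

By (F1), the modules $V(\nu+a\varpi)$ for varying $a$ share one underlying space, on which the $F_i$ act independently of $a$. Put $z=q^a$ and $[y]=(q^y-q^{-y})/(q-q^{-1})$. Then
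$$
E_iF_{i_1}\cdots F_{i_k}v=\sum_{j:\,i_j=i}\pm\,[a\delta_{is}+c_j]\;F_{i_1}\cdots\widehat{F_{i_j}}\cdots F_{i_k}v, \tag{4}
$$
where $c_j=(\alpha_i,\nu-\alpha_{i_{j+1}}-\dots-\alpha_{i_k})$ and the signs are Koszul signs. Call an operator *constant* if it is independent of $a$. Then $E_i$ and $K_i$ for $i\neq s$ are constant, as is $z^{-1}K_s$. Moreover,
$$
(q-q^{-1})E_s=zA-z^{-1}A'
$$
with $A$ and $A'$ constant.

For labels of height zero, the Cartan factor in (2) contributes exponents in $\frac N2+\mathbb Z$ to $z_i$ and $z_j$ at a crossing of $L_i$ with $L_j$. Distinct components cross an even number of times. Hence, for each $i$, the function $P_L^\lambda$ is $d(\lambda_i+a_i\omega)$ times a Laurent polynomial. For $\mu\geq2$ the possible denominators involve different variables, so $P_L^\lambda$ is itself a Laurent polynomial.

## 3. Intertwiners for large $z$

From now on,
$$
V=V(\Lambda),\qquad \Lambda=\tfrac N2\zeta_-+a\varpi,\qquad z=q^a .
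$$
This is the colour of height zero with $\lambda=0$. We have $(\Lambda,\Lambda)=Na=-(\Lambda,2\rho)$, so its twist is $1$.

Grade $V=V^0\oplus\dots\oplus V^N$ by the number of letters $F_s$. Then $\dim V=2^N$, $V^0=\Bbbk v$, and $F_iv=0$ for $i\ne s$. Let $v^*\in V^*$ take the value $1$ on $v$ and vanish on $V^k$ for $k>0$.

For rational functions of $z$, $\deg$ means the degree at infinity. We write $O(z^d)$ for a matrix whose entries have degree at most $d$.

**Lemma 1.** *If $k>0$ and $u\in V^k$ is killed by $A$ and by all $E_i$ with $i\ne s$, then $u=0$.*

*Proof.* By (4), these operators preserve the lattice in (F1). If $u\ne0$, rescale it so that it lies in the lattice and has nonzero reduction $\bar u\in\bigwedge^k\mathfrak g_{-1}$.

In the classical Kac module, $y\in\mathfrak g_1$ acts as $a\partial_y$ plus an operator independent of $a$. Here $\partial_y$ is contraction with the linear form $y'\mapsto\omega([y,y'])$ on $\mathfrak g_{-1}$, where $\omega$ is viewed as a character of $\mathfrak g_0$. Let $e_i$ be the classical generators. Comparing (4) with its classical version shows that $A$ reduces to $\partial_{e_s}$, while $E_i$ reduces to $e_i$.

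For $i\ne s$ we have $[e_i,\partial_y]=\partial_{[e_i,y]}$. Iterated brackets of these $e_i$ with $e_s$ span $\mathfrak g_1$. So every $\partial_y$ kills $\bar u$. The pairing $\omega([y,y'])$ is nondegenerate, because $(\omega,\beta)=1$ for every odd positive root $\beta$. Thus all contractions kill $\bar u$, which is impossible for $k>0$. ∎

Let $W$ be the $U$-module generated by an even vector $\xi$ of weight zero, subject to $E_i\xi=F_i\xi=0$ for $i\ne s$. It does not depend on $a$.

**Lemma 2.** *For typical $\Lambda$, the assignment $\xi\mapsto v\otimes v^*$ defines an isomorphism $\psi:W\to V\otimes V^*$. Its matrix entries are Laurent polynomials in $z$.*

*Proof.* The vector $v\otimes v^*$ satisfies the relations of $\xi$, so $\psi$ is defined. The statement about its entries follows from (4).

Every $F_i$ kills $v^*$, so
$$
F_i(u\otimes v^*)=z^{\delta_{is}}F_iu\otimes v^* . \tag{5}
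$$
Hence the image contains $V\otimes v^*$. Since $V^*$ is simple, $V^*=U^+v^*$. The identity $E_i(u\otimes\varphi)=E_iu\otimes\varphi\pm K_iu\otimes E_i\varphi$ now gives surjectivity by induction.

By (F1) and its counterpart for $U^+$, both $U^-/\sum_{i\ne s}U^-F_i$ and $U^+/\sum_{i\ne s}U^+E_i$ have dimension $2^N$. So $\dim U^+\xi\le2^N$. The space $U^+\xi$ is stable under $U^0$ and under the algebra $U_0^-$ generated by the $F_i$ with $i\neq s$.

Choose a graded complement $\mathcal K$ of $\sum_{i\ne s}U^-F_i$ in $U^-$. Induction on word length gives $U^-=\mathcal KU_0^-$. Therefore $W=\mathcal KU^+\xi$ has dimension at most $4^N$, and $\psi$ is bijective. ∎

A *vertex* is a family of morphisms $\Phi:T'\otimes V\to T\otimes V$, defined for generic $a$, where $T$ and $T'$ are fixed modules and the matrix entries of $\Phi$ lie in $\Bbbk(z)$. Its *expectation value* is the linear map
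$$
\langle\Phi\rangle:T'\to T,\qquad w\mapsto({\rm id}\otimes v^*)\,\Phi(w\otimes v).
$$
It preserves weight and parity. The next lemma is the main algebraic tool.

**Lemma 3.** *Suppose $\langle\Phi\rangle=z^d\,t+O(z^{d-1})$, where $t$ is constant and possibly zero. Then*
$$\Phi=z^d\,t\otimes{\rm id}_V+O(z^{d-1}).$$

*Proof.* Using the constant duality maps of $T'$, we may assume $T'=\Bbbk$. We may also assume $\Phi\ne0$. Write $\Phi=z^e\bar\Phi+O(z^{e-1})$ with $\bar\Phi$ constant and nonzero. It suffices to show that $\bar\Phi=t'\otimes{\rm id}_V$ for some $t'\in T$. Indeed, $z^et'$ is then the leading term of $\langle\Phi\rangle$, and the assertion follows.

Let $y_k$ be the component of $\bar\Phi(v)$ in $T\otimes V^k$. Taking leading coefficients in $\Delta(E_i)\Phi(v)=0$ gives
$$
(K_s\otimes A)y_k=0,\qquad (1\otimes E_i)y_k=-(K_i^{-1}E_i\otimes1)y_k\quad(i\ne s).
$$
Let $M\subset V^k$ be the smallest subspace with $y_k\in T\otimes M$. These equations show that $AM=0$ and that $E_iM\subset M$ for $i\ne s$. Sufficiently long words in the $E_i$ act by zero. So if $M\neq0$, it contains a nonzero vector killed by $A$ and by all these $E_i$. Lemma 1 then forces $k=0$. Thus $\bar\Phi(v)=t'\otimes v$, with $t'$ even.

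For $i\ne s$ the operator $\Delta(F_i)$ is constant, so $\bar\Phi F_i=\Delta(F_i)\bar\Phi$. Applying this to $v$ gives $F_it'=0$. For $i=s$ we have $\Delta(F_s)=1\otimes F_s+O(z^{-1})$, so $\bar\Phi F_s=(1\otimes F_s)\bar\Phi$.

Consequently $\bar\Phi(u)=t'\otimes u$ implies $\bar\Phi(F_iu)=t'\otimes F_iu$ for every $i$. Since $V=U^-v$, this proves the lemma. ∎

An *auxiliary colour* is a fixed module $X=V(\kappa)$, where $\kappa$ is a typical label with $(\varpi,\kappa)=0$. Its weights $\nu$ satisfy $(\varpi,\nu)\in\mathbb Z_{\le0}$. Let $X^0$ be the sum of the weight spaces with $(\varpi,\nu)=0$, and let $\pi_X$ be the projection onto $X^0$. The space $X^0$ is even, and it is the simple $U_q(\mathfrak s)$-module determined by $\kappa$. We use the same notation for tensor products of auxiliary colours, so $\pi_{X\otimes Y}=\pi_X\otimes\pi_Y$.

We need three vertices:
$$
\begin{aligned}
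\Phi_{\rm out}&=(\psi^{-1}\otimes{\rm id}_V)({\rm id}_V\otimes\widetilde{\rm coev}) &&:\ V\to W\otimes V,\\
\Phi_{\rm in}&=({\rm id}_V\otimes{\rm ev})(\psi\otimes{\rm id}_V) &&:\ W\otimes V\to V,\\
H_X&=c_{V,X}\,c_{X,V} &&:\ X\otimes V\to X\otimes V .
\end{aligned}
$$

**Lemma 4.** *Let $X$ be a tensor product of auxiliary colours. Then*
$$
\langle\Phi_{\rm out}\rangle=z^{-N}\xi,\qquad \langle\Phi_{\rm in}\rangle=z^{2N}\xi'+O(z^{2N-1}),\qquad \langle H_X\rangle=\pi_X+O(z^{-1}),
$$
*for some constant linear form $\xi'$ on $W$.*

*Proof.* The first formula follows from $K_{2\rho}v=z^{-N}v$.

Next, $\langle\Phi_{\rm in}\rangle(w)$ is the coefficient of $v\otimes v^*$ in $\psi(w)$. It suffices to take $w=u^+u^-\xi$, where $u^+$ and $u^-$ are words in the $E_i$ and the $F_i$ respectively. Suppose $u^-$ has $k$ letters $F_s$. By (5) and the formula for $\Delta E_i$, the coefficient is $z^k\,v^*(u^+u^-v)$. It vanishes unless $k\le N$ and $u^+$ has exactly $k$ letters $E_s$. Each $E_s$ is $O(z)$, so the degree is at most $2N$.

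Finally, the $E_i$ kill $v$, and $v^*$ kills the images of the $F_i$. So only the term $1\otimes1$ of (2) contributes to $\langle H_X\rangle$. On vectors of weight $\nu$ this gives
$$
\langle H_X\rangle=q^{2(\Lambda,\nu)} . \tag{6}
$$
For the weights of $X$, this equals $z^{2(\varpi,\nu)}$, which proves the last formula. ∎

## 4. Seifert surfaces pierced by a link

Let $S\subset S^3$ be a compact connected oriented surface with nonempty boundary $B$, and put $b=1-\chi(S)$. Let $C$ be a framed oriented link, possibly empty, disjoint from $B$. Assume that $C$ meets $S$ transversely and that **all intersections are positive**. Colour every component of $B$ by $V$, and give the components of $C$ auxiliary colours.

**Proposition 5.** *There is $\tau(S,C)\in\Bbbk$ such that*
$$
F'(B\cup C)/d(\Lambda)=\tau(S,C)\,z^{Nb}+O(z^{Nb-1}).
$$

In particular $\tau(S,\emptyset)=\tau(S)$. Since $d(\Lambda)\doteq z^{-N}(1+O(z^{-1}))$, the proposition gives
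$$
F'(B\cup C)\doteq\tau(S,C)\,z^{-N\chi(S)}+O(z^{-N\chi(S)-1}). \tag{7}
$$

*Proof.* Write $S$ as a disc $D$ containing $S\cap C$, with $b$ bands attached. Put a point of $\partial D\cap B$ at infinity. Isotope so that $D$ is the right half of the plane of the diagram, bounded by a vertical line oriented upwards. Push the rest of $S\cup C$ to the left of this line.

Along the line, at different heights, we now see the $2b$ feet of the bands and one *hook* for each point of $S\cap C$. A hook is an arc of $C$ that arrives from the left, passes around the line, and returns to the left. Since the intersections are positive, a hook of colour $X$ is the vertex $H_X$.

The two edges of a band are antiparallel and coloured $V$. Since $S$ is oriented, we may replace them by the framed core of the band, oriented arbitrarily and coloured $V\otimes V^*$. Insert $\psi\psi^{-1}$ at the start of the core and slide $\psi$ to its end. The core is now coloured $W$, and its two feet are the vertices $\Phi_{\rm out}$ and $\Phi_{\rm in}$.

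The rest of the diagram, which we call the *outer tangle*, is coloured by $W$ and by auxiliary colours. Its operator is therefore constant. By Lemmas 3 and 4, each band contributes degree at most $-N+2N=N$, and each hook contributes degree at most $0$. ∎

By Lemma 3, the proof also gives the following rule.

> **Rule.** To compute $\tau(S,C)$, erase the vertical line, and replace $\Phi_{\rm out}$, $\Phi_{\rm in}$ and $H_X$ by the linear maps $\xi$, $\xi'$ and $\pi_X$. If part of $C$ is instead drawn as some other vertex with expectation value $t+O(z^{-1})$, replace that vertex by $t$.

**Proof of Theorem C.** By definition, $S_1\cap S_2$ is a polygon $D$ in a 2-sphere, and $S_1\setminus D$ and $S_2\setminus D$ lie on opposite sides of the sphere. Each $S_j$ is connected, so it can be presented as $D$ with bands attached on its own side of the sphere. Take the sphere as the plane of the diagram. Then the bands of one summand lie entirely in front of the bands of the other.

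Using duality, regard all feet as vertices $V\to T_k\otimes V$. The Rule gives
$$\tau(S)=G(t_1\otimes\dots\otimes t_{2b}),$$
where $G$ is the operator of the outer tangle and each $t_k$ is even of weight zero. The same formula holds for $S_j$, with its own operator $G_j$ and its own subfamily of the $t_k$.

Slide the front layer sideways until the two layers are separated. Choose the direction that makes the new crossings positive. After possibly exchanging the indices, we obtain $G=(G_1\otimes G_2)\circ\sigma$. Here $\sigma$ is a product of braidings $c_{T,T'}$, with $T$ always in the second family and $T'$ always in the first.

Expand these braidings by (2). Every term $\Theta_\gamma$ with $\gamma>0$ strictly raises the total weight of the first family, and no term lowers it. But $G_1$ vanishes on vectors of nonzero weight. So only the terms $1\otimes1$ contribute. On even vectors of weight zero, these terms just permute the factors. Hence $\tau(S)=\tau(S_1)\tau(S_2)$. ∎

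**Corollary 6.** *If $S$ is the fibre surface of a fibred link, then $\tau(S)\doteq1$.*

*Proof.* For a disc, $\tau=1$. The derivation of (6) applies to any module $X$. Take $X=V$ or $X=V^*$, and close the $X$ strand on the left. By (F1), the values of $F'/d(\Lambda)$ on the positive and negative Hopf links are
$$
{\rm str}_V\,q^{\pm2(\Lambda+\rho,{\rm wt})}=z^{\pm N}\prod_\beta\left(1-z^{\mp2}q^{\mp2(\rho,\beta)}\right).
$$
In both cases the coefficient of $z^N$ is a $q$-monomial. So $\tau\doteq1$ for both Hopf bands.

Giroux and Goodman [GG] proved that every fibre surface in $S^3$ is obtained from a disc by plumbing and deplumbing Hopf bands. Theorem C finishes the proof. ∎

## 5. Closed braids in an open book

Let $S$ be a page of an open book of $S^3$ with binding $B$. A *closed braid* is a link in $S^3\setminus B$ that is positively transverse to all pages.

We use Markov's theorem for open books [Sk, Su]; see also [Pa]. It states that two closed braids which are isotopic as oriented links are related by braid isotopies, positive and negative stabilisations, and their inverses. A stabilisation is the classical Markov move, performed in a small ball around an arc of $B$.

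**Proposition 7.** *Let $C$ be a closed braid with auxiliary colours $X_i$. Let $J_C$ be its $U_q(\mathfrak s)$-invariant with colours $X_i^0$. Then $\tau(S,C)\doteq J_C$.*

*Proof.* **A local computation.** Let $\sigma$ be a classical braid on $k$ strands, with auxiliary colours $Y_1,\dots,Y_k$ compatible with its closure $\hat\sigma$. Put $Y=Y_1\otimes\dots\otimes Y_k$, and consider the vertex $(\sigma\otimes{\rm id}_V)H_Y$. Close either all $k$ strands, or the first $k-1$ strands, on the left. Call the resulting vertices $\Phi_\sigma$ and $\Phi'_\sigma$.

Geometrically, $\Phi_\sigma$ is the closed braid $\hat\sigma$ placed around a short arc of $B$. The vertex $\Phi'_\sigma$ is the same picture with its outermost strand cut open, and it can be substituted for a hook.

By Lemma 4, their expectation values are, up to $O(z^{-1})$, the full and partial quantum traces of $\sigma\circ\pi_Y$. The operator $\sigma$ preserves $Y^0$. On $Y_i^0\otimes Y_j^0$, the terms $\Theta_\gamma$ with $(\omega,\gamma)>0$ vanish. So the braiding there is a $q$-monomial times the braiding of $U_q(\mathfrak s)$. Also $K_{2\rho}\doteq K_{2\rho_0}$ on $Y_i^0$, because $\rho_1$ is orthogonal to the even roots. Therefore
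$$
\langle\Phi_\sigma\rangle\doteq J_{\hat\sigma}+O(z^{-1}),\qquad
\langle\Phi'_\sigma\rangle\doteq\frac{J_{\hat\sigma}}{\dim_qY_k^0}\,\pi_{Y_k}+O(z^{-1}). \tag{8}
$$

**Invariance.** Up to $\doteq$, the number $\tau(S,C)$ is unchanged by braid isotopy and by changes of framing, because it is a coefficient of $F'(B\cup C)/d(\Lambda)$.

Consider a stabilisation. After a braid isotopy, the arc to be stabilised crosses $S$ close to $B$. We can choose the disc $D$ so that this arc is a hook. The stabilisation replaces that hook by $\Phi'_\sigma$, with $k=2$ and $\sigma=\sigma_1^{\pm1}$. Since $\hat\sigma$ is an unknot, (8) and the Rule show that $\tau(S,C)$ changes by a $q$-monomial.

By Markov's theorem, $\tau(S,C)$ therefore depends, up to $\doteq$, only on the isotopy class of the coloured link $C$ in $S^3$. The uncoloured form of Markov's theorem suffices for this. Given two isotopic coloured closed braids, use vertices $\Phi'_\sigma$ to tie the same local knots into corresponding components, chosen so that the components acquire pairwise distinct knot types. By (8), both values of $\tau$ are multiplied by the same nonzero factor, up to $\doteq$. Any sequence of Markov moves between the new links must match corresponding components.

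**Evaluation.** By Alexander's theorem, $C$ is isotopic to the closure of a classical braid $\sigma$. We may therefore replace $C$ by the single vertex $\Phi_\sigma$. The Rule, (8) and Corollary 6 give $\tau(S,C)\doteq J_C\,\tau(S)\doteq J_C$. ∎

## 6. Proofs of Theorems A and B

By (P3), we may assume that every $\lambda_i$ is typical. For an integral class $\phi=(n_1,\dots,n_\mu)$ with nonzero entries, put
$$p_\phi(z)=P_L^\lambda(z^{n_1},\dots,z^{n_\mu}).$$

**Proposition 8.**

1. $\deg p_\phi\le N\big(x(\phi)+2\mu-2\big)$.
2. *If $\phi$ is fibred and $L$ is not the unknot, then $p_\phi\doteq J_L^\lambda\,z^{Nx(\phi)}+O(z^{Nx(\phi)-1})$.*

*Proof.* By (P2), we may assume that all $n_i>0$. Choose large framings $\ell_{ii}$, and put
$$
r_i=\sum_j\ell_{ij}n_j>0,\qquad R=\sum_i(n_i-1)r_i .
$$
Thus $r_i$ is the value of $\phi$ on the framing longitude of $L_i$.

Replace $L_i$ by $n_i+1$ copies, parallel along the framing. Colour $n_i$ of them by $V$; over all $i$, these form a link $B$. Give the remaining copy the auxiliary colour $X_i=V(\kappa_i)$, where $\kappa_i=\lambda_i-(\omega,\lambda_i)\zeta_-$. These remaining copies form a link $C$ isotopic to $L$.

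**Step 1: the invariant of the cable.** By (F1), the character of $X_i\otimes V^{\otimes n_i}$ is the character of $\bigwedge\mathfrak g_{-1}$ times that of a $\mathfrak g_0$-module. So by (F2), for generic $a$, this tensor product is a direct sum of modules $V(\nu+n_ia\varpi)$, up to parity. The finite list of labels $\nu$ depends neither on $a$ nor on the framings. Their heights have the form
$$
\eta(\nu)=\tfrac N2(n_i-1)-k(\nu),\qquad k(\nu)\in\mathbb Z_{\ge0}.
$$
The part of the tensor product on which $(\varpi,{\rm wt})$ is largest is $X_i^0\otimes v^{\otimes n_i}$, which is simple over $U_q(\mathfrak s)$. So exactly one summand has $k(\nu)=0$, and for that summand $\bar\nu=\lambda_i$.

The cabling rule and (3) give
$$
F'(B\cup C)=z^{NR}\sum_{\nu_1,\dots,\nu_\mu}\pm\,z^{-2\sum_ik(\nu_i)r_i}\;P_L^{\bar\nu}(z^{n_1},\dots,z^{n_\mu}).
$$
By (P1), the degrees of the finitely many functions $P_L^{\bar\nu}(z^{n_1},\dots,z^{n_\mu})$ do not depend on the framings. For sufficiently large framings we therefore have
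$$
z^{-NR}F'(B\cup C)\doteq p_\phi(z)+O(z^{-1}). \tag{9}
$$

**Step 2: a Seifert surface for $B$.** Use the framing to identify a tubular neighbourhood of $L_i$ with $D^2\times S^1$. In it, $B$ is $\{w_1,\dots,w_{n_i}\}\times S^1$ and $C$ is $\{w_0\}\times S^1$. On the complement of $B$ define
$$
f_i(w,u)=u^{r_i}\prod_{k=1}^{n_i}\frac{w-w_k}{|w-w_k|}\in S^1 .
$$
This is a fibration, and near $B$ it is an open book with binding $B$. The link $C$ is positively transverse to its fibres. On the boundary torus, $f_i$ is a fibration representing the restriction of $\phi$.

A fibre is an $r_i$-fold cover of the disc with $n_i$ punctures. It is connected, because a meridian of $B$ maps with degree one. Its closure $\Sigma_i$ therefore is a connected surface with $\chi(\Sigma_i)=-(n_i-1)r_i$.

Choose a norm-minimising surface $\Sigma\subset E_L$ dual to $\phi$. Cap off inessential boundary circles, join adjacent oppositely oriented boundary circles by annuli, and discard closed components. These operations do not increase the Thurston complexity. They preserve the dual class, since a closed surface in $S^3$ has zero intersection number with every loop.

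Now $-\chi(\Sigma)\le x(\phi)$, and $\Sigma$ meets each boundary torus in coherently oriented parallel curves. After an isotopy these curves match those of $\Sigma_i$. The union $S_0=\Sigma\cup\bigcup_i\Sigma_i$ is an oriented surface with boundary $B$. It meets $C$ only positively, and
$$-\chi(S_0)\le x(\phi)+R .$$
Every component of $S_0$ contains some $\Sigma_i$, so there are at most $\mu$ components.

Since $S_0$ has no closed components, its complement is connected. We can thus join its components by at most $\mu-1$ tubes that respect orientations and miss $C$. The resulting connected surface $S$ satisfies $-\chi(S)\le x(\phi)+R+2\mu-2$. Part 1 follows from (7) and (9).

**Step 3: the fibred case.** Suppose $\phi$ is represented by a fibration with fibre $\Sigma$. Homotopic fibrations of a torus over the circle are isotopic. We may therefore glue this fibration to the maps $f_i$. The result is an open book of $S^3$ with binding $B$, in which $C$ is a closed braid. Its page $S=\Sigma\cup\bigcup_i\Sigma_i$ is connected.

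Fibres are norm-minimising [Th], and $\Sigma$ has no disc components because $L$ is not the unknot. Hence $-\chi(S)=x(\phi)+R$. By Proposition 7, $\tau(S,C)\doteq J_L^\lambda$. Part 2 follows from (7) and (9), since $x(\phi)\ge0$. ∎

Call an integral class $\phi$ *generic* if its entries are nonzero and, when $\mu\ge2$, distinct terms of $P_L^\lambda$ have distinct $\phi$-degrees. This excludes finitely many hyperplanes, so the rays through generic classes are dense. For generic $\phi$ we have $\deg p_\phi=\deg_\phi P_L^\lambda$.

**Proof of Theorem A.** We may assume $P_L^\lambda\ne0$. Let $\phi$ be generic, and apply Proposition 8(1) to $k\phi$ for a positive integer $k$. This gives
$$
k\deg_\phi P_L^\lambda\le N\big(k\,x(\phi)+2\mu-2\big).
$$
Dividing by $k$ and letting $k\to\infty$ proves the inequality for $\phi$. Both sides of that inequality are continuous and positively homogeneous in $\phi$, so it holds for all real classes. ∎

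**Proof of Theorem B.** For a knot, apply Proposition 8(2) to $\phi=\pm1$. The statement about the normalised polynomial follows from the formula for $d$ in (F3).

Now let $\mu\ge2$. By [Th], $\phi$ lies in an open cone $\Omega$ whose integral points are fibred and on which $x$ is linear, say $x(\phi')=\mathbf e\cdot\phi'$. Proposition 8(2) shows that $P_L^\lambda\ne0$. For generic $\phi'\in\Omega$, it also shows that $\deg_{\phi'}P_L^\lambda=N\mathbf e\cdot\phi'$, with leading coefficient $\doteq J_L^\lambda$.

By continuity, the support function of the Newton polytope equals $\phi'\mapsto N\mathbf e\cdot\phi'$ on all of the open set $\Omega$. Hence $N\mathbf e$ is a vertex of the polytope, and it is the unique maximiser of every class in $\Omega$, including $\phi$. Its coefficient is $\doteq J_L^\lambda$. ∎

## 7. Comparison with the Alexander norm

Take $\mathfrak g=\mathfrak{sl}(2|1)$, $\lambda=0$ and $\mu\ge2$, and write $P_L=P_L^0$. Garoufalidis and Yu [GY] proved that, suitably normalised, $P_L$ specialises at $q=1$ to $\Delta_L(z_1^2,\dots,z_\mu^2)^2$. Let $\|\cdot\|_A$ be McMullen's Alexander norm. When $\Delta_L\neq0$, their result and Theorem A give
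$$
\|\phi\|_A\le\tfrac14\left(\deg_\phi P_L+\deg_{-\phi}P_L\right)\le x(\phi).
$$
So Theorem A is at least as strong as McMullen's inequality for links in $S^3$. For links with a connected alternating diagram, $\|\cdot\|_A=x$ by [OS], so Theorem A is an equality for all $\phi$. Equality for all $\phi$ can also hold when the Alexander polynomial gives no information.

**Proposition 9.** *Let $L'$ consist of two parallel copies of a trefoil $K$, with linking number zero. Let $L''$ be any link with at least two components and a connected alternating diagram. Let $L$ be $L'$ or a connected sum $L'\#L''$. Then $\Delta_L=0$, but $\deg_\phi P_L=2x(\phi)$ for every $\phi$.*

*Proof.* The link $L'$ is a boundary link, so $\Delta_{L'}=0$. The connected sum formula gives $\Delta_{L'\#L''}=0$.

The tensor product of the two colours of $L'$ has three typical summands, whose $\mathfrak{sl}_2$-modules have dimensions $1,2,1$. By the cabling rule and (3), $P_{L'}(z_1,z_2)$ is a signed sum of three functions $P_K^{\bar\nu}(z_1z_2)$. By Theorem B, the coefficients of $(z_1z_2)^{\pm2}$ in this sum have the form
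$$m_1+m_2\,(q+q^3+q^5-q^9)+m_3,$$
up to replacing $q$ by $q^{-1}$. Here the $m_j$ are $q$-monomials, and the middle factor is the unnormalised Jones polynomial of the trefoil. Two monomials cannot cancel four, so these coefficients are nonzero. Hence $\deg_\phi P_{L'}=2|\phi_1+\phi_2|$.

The annulus between the two components gives $x(1,-1)=0$. A genus one Seifert surface for one component that misses the other gives $x(1,0)\le1$. Thus $x(\phi)\le|\phi_1+\phi_2|$, and Theorem A gives equality for $L'$.

Now form the connected sum along the component with index $1$. Let $\phi'$ and $\phi''$ be the classes that $\phi$ induces for the two summands. By (F3), $P_L\doteq P_{L'}P_{L''}/P_{\rm unknot}(z_1)$. Therefore
$$
\deg_\phi P_L=2\big(x(\phi')+x(\phi'')+|\phi_1|\big).
$$
For integral $\phi$ with $\phi_1\ne0$, glue norm-minimising surfaces for $\phi'$ and $\phi''$ along $|\phi_1|$ arcs in the summing annulus. This shows that $x(\phi)\le x(\phi')+x(\phi'')+|\phi_1|$. Theorem A gives equality for these classes, and homogeneity and continuity give it for all $\phi$. ∎

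## References

[ALV] C. Anghel, D. López Neumann, R. van der Veen, *The top coefficient of the Links–Gould invariant is Murasugi-sum multiplicative*, arXiv:2610.09354.

[EV] P. Etingof, A. Varchenko, *Exchange dynamical quantum groups*, Comm. Math. Phys. 205 (1999).

[Ge] N. Geer, *Some remarks on quantized Lie superalgebras of classical type*, J. Algebra 314 (2007).

[GG] E. Giroux, N. Goodman, *On the stable equivalence of open books in three-manifolds*, Geom. Topol. 10 (2006).

[GHKKW] S. Garoufalidis, M. Harper, R. Kashaev, B.-M. Kohli, E. Wagner, *On the colored Links–Gould polynomial*, arXiv:2509.10911.

[GL] S. Garoufalidis, D. López Neumann, *Genus bounds for knot polynomials of Lie superalgebras*, arXiv:2607.11735.

[GP] N. Geer, B. Patureau-Mirand, *Multivariable link invariants arising from Lie superalgebras of type I*, J. Knot Theory Ramifications 19 (2010).

[GPT] N. Geer, B. Patureau-Mirand, V. Turaev, *Modified quantum dimensions and re-normalized link invariants*, Compos. Math. 145 (2009).

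[GY] S. Garoufalidis, T. Yu, *Skein theory for $\mathfrak{sl}_{2|1}$-webs*, arXiv:2611.38805.

[Ha] K. Habiro, *Bottom tangles and universal invariants*, Algebr. Geom. Topol. 6 (2006).

[Ka] V. Kac, *Representations of classical Lie superalgebras*, Lecture Notes in Math. 676, Springer, 1978.

[KT] B.-M. Kohli, G. Tahar, *A lower bound for the genus of a knot using the Links–Gould invariant*, arXiv:2310.15617.

[LV1] D. López Neumann, R. van der Veen, *Genus bounds from unrolled quantum groups at roots of unity*, arXiv:2312.02070.

[LV2] D. López Neumann, R. van der Veen, *A plumbing-multiplicative function from the Links–Gould invariant*, arXiv:2502.12899.

[Mc] C. McMullen, *The Alexander polynomial of a 3-manifold and the Thurston norm on cohomology*, Ann. Sci. École Norm. Sup. 35 (2002).

[OS] P. Ozsváth, Z. Szabó, *Link Floer homology and the Thurston norm*, J. Amer. Math. Soc. 21 (2008).

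[Pa] E. Pavelescu, *Braiding knots in contact 3-manifolds*, Pacific J. Math. 253 (2011).

[Sk] R. Skora, *Closed braids in 3-manifolds*, Math. Z. 211 (1992).

[Su] P. Sundheim, *The Alexander and Markov theorems via diagrams for links in 3-manifolds*, Trans. Amer. Math. Soc. 337 (1993).

[Th] W. Thurston, *A norm for the homology of 3-manifolds*, Mem. Amer. Math. Soc. 59 (1986), no. 339.

[Ya] H. Yamane, *Quantized enveloping algebras associated with simple Lie superalgebras and their universal R-matrices*, Publ. RIMS 30 (1994).
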